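\documentclass[11pt,a4paper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{obs}[thm]{Observation}
\newtheorem*{rem}{Remark}
\newenvironment{restated}[1]{\par\medskip\noindent\textbf{Theorem~\ref{#1} (restated).}\itshape}{\par\medskip}

\def\zR{\mathbb{R}}
\def\zC{\mathbb{C}}
\def\zE{\mathbb{E}}
\def\cH{\mathcal{H}}
\def\ii{\mathrm{i}}
\def\eps{\varepsilon}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title{The Lee--Yang theorem for all $O(N)$ ferromagnets, and implications for approximate counting}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the ferromagnetic $O(N)$ model, in which every vertex of a graph carries a unit vector in $\zR^N$. The Lee--Yang theorem states that the partition function can vanish only when the external field is purely imaginary. It has been known for $N\leq 3$ since the 1970s. We prove it for every $N$, on every graph and at every temperature. The result allows non-uniform complex fields and anisotropic couplings, and it also covers the $N$-component $|\phi|^4$ model. The proof uses the Fourier transform to turn the spin system into a holant problem built from pairing gadgets. The main new step shows that a heat flow of Lorentzian signature preserves stability of polynomials with respect to a convex cone. As an application, we obtain a deterministic fully polynomial-time approximation scheme for the partition function on bounded-degree graphs, for every $N$, every temperature and every non-zero field.
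\end{abstract}

\section{Introduction}

An \emph{$O(N)$ model} is specified by a finite graph $G=(V,E)$, an inverse temperature $\beta\geq 0$ and an external field $h$. A configuration assigns to each vertex $j$ a unit vector $s_j\in\zR^N$, called its spin. We write $s_j=(s_j^0,s_j^\perp)\in\zR\times\zR^{N-1}$, where the first coordinate points along the field. The \emph{partition function} is
\begin{equation}\label{eq:ON}
 Z_G(\beta,h)=\int\exp\Big(\beta\sum_{jk\in E}s_j\cdot s_k+h\sum_{j\in V}s_j^0\Big)\prod_{j\in V}\sigma(ds_j),
\end{equation}
where $\sigma$ is the uniform probability measure on the unit sphere. For example, if $N=1$ then each spin is $+1$ or $-1$, and \eqref{eq:ON} is the partition function of the ferromagnetic Ising model. The cases $N=2$ and $N=3$ are the XY model and the classical Heisenberg model.

The complex zeros of $Z_G$ matter both in statistical physics and in approximate counting. A phase transition can occur only where zeros approach the real axis as the graph grows. In the other direction, a zero-free region often yields an efficient approximation algorithm \cite{Barvinok,PR}.

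For $N=1$, Lee and Yang \cite{LY} proved that every zero of $h\mapsto Z_G(\beta,h)$ is purely imaginary. Simon and Griffiths \cite{SG} and Newman \cite{Newman} extended this to other one-component spins. The cases $N=2$ and $N=3$ follow from the work of Asano \cite{Asano} and of Suzuki and Fisher \cite{SF} on quantum spins; see Dunlop and Newman \cite{DN}. Lieb and Sokal \cite{LS} gave a general theorem for $N\leq 2$. For larger $N$, their method needs a sufficiently anisotropic interaction, which excludes \eqref{eq:ON}.

To our knowledge, the question has remained open for every $N\geq 4$; see \cite{FR} for a discussion. Kozitsky \cite{Kozitsky} recently treated even $N$ when the graph is a one-dimensional chain. Other recent Lee--Yang results concern qubits and fermions \cite{WBGL,RMZT}.

In this paper, we settle the question for all $N$ and all graphs. We work with a more general model. Each edge $jk$, written in a fixed order, has a coupling $J_{jk}\geq 0$ and a real $(N-1)\times(N-1)$ matrix $M_{jk}$ of operator norm at most~$1$. Each vertex $j$ has a measure $\nu_j$ on $\zR^N$ and a field $h_j\in\zC^N$. Set
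\begin{equation}\label{eq:general}
\begin{split}
 \cH(s)&=\sum_{jk\in E}J_{jk}\big(s_j^0s_k^0+s_j^\perp\cdot M_{jk}s_k^\perp\big),\\
 Z(\mathbf h)&=\int\exp\Big(\cH(s)+\sum_{j\in V}h_j\cdot s_j\Big)\prod_{j\in V}\nu_j(ds_j).
\end{split}
\end{equation}
The measures are required to be \emph{admissible} (Definition~\ref{def:admissible}). The measure $\sigma$ is admissible. So is the $|\phi|^4$ measure $\exp(-a|s|^4+b|s|^2)\,ds$, for all $a>0$ and $b\in\zR$.

\newcommand{\stateLY}{Let $N\geq 1$ and suppose that every $\nu_j$ is admissible. Then $Z(\mathbf h)\neq 0$ whenever
\[
 \re h_j^0>|\im h_j^\perp|\qquad\text{for all }j\in V.
\]
In particular, for every graph $G$ and every $\beta\geq 0$, all zeros of $h\mapsto Z_G(\beta,h)$ are purely imaginary.}
\begin{thm}\label{thm:LY}
\stateLY
\end{thm}

By the usual argument with Vitali's theorem, it follows that the free energy of the $O(N)$ model on $\mathbb{Z}^d$ is analytic in $h$ for real $h\neq 0$, for all $N$, $d$ and $\beta$.

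Our application of Theorem~\ref{thm:LY} is algorithmic. A \emph{fully polynomial-time approximation scheme} (FPTAS) is a deterministic algorithm which, given $G$ and $\eps\in(0,1)$, approximates the partition function within a factor $e^{\pm\eps}$ in time polynomial in $|V|$ and $1/\eps$.

\newcommand{\statealg}{Fix positive integers $N$ and $\Delta$ and a rational $\beta\geq 0$, and consider graphs of maximum degree at most $\Delta$.
\begin{enumerate}
 \item For every fixed rational $h\neq 0$, there is an FPTAS for $Z_G(\beta,h)$.
 \item For every fixed $\eta>0$, there is a deterministic polynomial-time algorithm that approximates $\log Z_G(\beta,0)$ with additive error at most $\eta|V|$.
\end{enumerate}}
\begin{thm}\label{thm:alg}
\statealg
\end{thm}

For $N=1$, the first part is due to Liu, Sinclair and Srivastava \cite{LSS}. At zero field, randomised approximation schemes on all graphs were given by Jerrum and Sinclair for $N=1$ \cite{JS} and by Miao for $N=2$ \cite[Appendix~A]{Miao}. We do not obtain such a scheme at zero field for general $N$. Also, Theorem~\ref{thm:LY} does not cover every rotation-invariant measure that has the Lee--Yang property at a single vertex, since admissibility requires this property to survive Gaussian reweighting.

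Part of our proof resembles the method of Backens, Bulatov, Goldberg, McQuillan and \v{Z}ivn\'y \cite{BBGMZ} for ferromagnetic Boolean counting problems, which develops the subgraph expansion of \cite{JS}. They use the Fourier transform to replace the spin system by a holant problem with nonnegative constraints. They then replace each constraint by a gadget that pairs up half-edges, which leads to a problem about matchings. Two similar moves appear in Section~\ref{sec:LY}. The Fourier transform of a vertex measure factorises into pairing gadgets, and the edges become a differential operator, as in \cite{LS}.

What remains is to prove an analogue of the Heilmann--Lieb theorem \cite{HL} for matchings whose half-edges have $N$ colours. The obvious analogue is false when $N\geq 3$; see the remark at the end of Section~\ref{sec:LY}. It becomes true if we first complete the square on every edge, replacing $s_j\cdot s_k$ by $\frac12|s_j+s_k|^2$. For unit spins this changes the partition function only by a constant factor. The reason that it helps is the following theorem, whose terms are defined in Section~\ref{sec:stable}.

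\newcommand{\stateflow}{Let $C\subseteq\zR^m$ be a non-empty open convex cone and let $D$ be a $C$-dominated operator. If $f$ is a $C$-stable polynomial, then so is $e^{-D}f$.}
\begin{thm}\label{thm:flow}
\stateflow
\end{thm}

The basic example is the wave operator $D=\partial_0^2-\partial_1^2-\dots-\partial_{N-1}^2$, with $C$ the forward light cone. Linear operators that preserve stability with respect to the positive orthant were classified by Borcea and Br\"and\'en \cite{BB}, but the light cone is not a linear image of an orthant when $N\geq 3$. In Section~\ref{sec:flow} we instead follow the flow $e^{-\tau D}$ and show that real roots cannot collide. The one-variable form of this argument is familiar from work on the de Bruijn--Newman constant \cite{CSV}. Theorem~\ref{thm:alg} is proved in Section~\ref{sec:alg}.

\section{Definitions and preliminaries}

For complex vectors $x$ and $y$, we write $x\cdot y=\sum_\ell x_\ell y_\ell$, without conjugation, and $|x|$ for the usual Hermitian norm. For a real vector $a$, the derivative in direction $a$ is denoted $\partial_a$. If $D$ is a homogeneous second-order differential operator with constant coefficients, then $e^{D}$ acts on polynomials through its power series, which terminates.

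We often use Hurwitz's theorem: on a connected open subset of $\zC^m$, a locally uniform limit of zero-free holomorphic functions is either zero-free or identically zero.

\subsection{Fourier transforms of spin measures}

It is convenient to write Fourier transforms without the factor $\ii$, and to allow complex arguments.

\begin{dfn}\label{def:admissible}
A non-zero Borel measure $\nu$ on $\zR^N$ is \emph{admissible} if, for every $b\in\zR$, the integral $\int e^{b|s|^2}\nu(ds)$ is finite and
\begin{equation}\label{eq:product}
 \int e^{b|s|^2+h\cdot s}\,\nu(ds)=c\prod_{r}\Big(1+\frac{h\cdot h}{\rho_r}\Big)\qquad\text{for all }h\in\zC^N.
\end{equation}
Here $c>0$, and $(\rho_r)$ is a finite or infinite sequence of positive numbers with $\sum_r1/\rho_r<\infty$. Both may depend on $b$.
\end{dfn}

The next lemma collects two standard examples.

\begin{lem}\label{lem:examples}
For every $N\geq 1$, the measure $\sigma$ is admissible, and so is $\exp(-a|s|^4+b|s|^2)\,ds$ for all $a>0$ and $b\in\zR$.
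\end{lem}
\begin{proof}
On the sphere, the factor $e^{b|s|^2}$ is constant. Writing $\zeta=h\cdot h$, we have
\begin{equation}\label{eq:bessel}
 \int e^{h\cdot s}\sigma(ds)=\Gamma(N/2)\sum_{k\geq 0}\frac{(\zeta/4)^k}{k!\,\Gamma(k+N/2)}=\prod_{r\geq 1}\Big(1+\frac{\zeta}{\rho_r}\Big),
\end{equation}
where the $\rho_r$ are the squares of the positive zeros of the Bessel function $J_{N/2-1}$. This is the classical product formula for Bessel functions of order greater than $-1$ \cite[Chapter~15]{Watson}.

The second family is closed under multiplication by $e^{b'|s|^2}$, so it suffices to factorise the transform of each member. By \eqref{eq:bessel} and polar coordinates, this transform is a positive multiple of
\[
 \Phi_N(\zeta)=\sum_{k\geq 0}\frac{(\zeta/4)^k}{k!\,\Gamma(k+N/2)}\int_0^\infty t^{2k+N-1}e^{-at^4+bt^2}\,dt .
\]
The transform is at most $\exp(O(1+|h|^{4/3}))$ in absolute value, so $\Phi_N$ has order at most $2/3$. By Hadamard's theorem, it has the required product form provided that all its zeros are real and negative.

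For $N=1$ and $N=2$, this is the single-vertex case of the Lee--Yang theorem for the $|\phi|^4$ model \cite{SG,DN}. For larger $N$, use the identity $\Phi_{N+2}=4\Phi_N'$. Apply the Gauss--Lucas theorem to the partial products of $\Phi_N$, and then Hurwitz's theorem. This shows that all zeros of $\Phi_{N+2}$ lie in $(-\infty,0]$. Finally, $\Phi_{N+2}(0)>0$.
\end{proof}

\subsection{Stable polynomials and dominated operators}\label{sec:stable}

Let $C\subseteq\zR^m$ be a non-empty open convex cone. The following notion is standard; see \cite{JT}.

\begin{dfn}
A polynomial $f$ in $m$ variables with real coefficients is \emph{$C$-stable} if $f(z)\neq 0$ for all $z\in\zC^m$ with $\im z\in C$.
\end{dfn}

Products and real translates of $C$-stable polynomials are clearly $C$-stable.

\begin{lem}\label{lem:basic}
Let $f$ be a real polynomial of degree $d$.
\begin{enumerate}
 \item\label{p:parts} If $f$ is $C$-stable, then so are its non-zero homogeneous parts of highest and of lowest degree. Neither of them vanishes at any point of $C$.
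 \item\label{p:lines} The polynomial $f$ is $C$-stable if and only if, for all $x\in\zR^m$ and $e\in C$, the polynomial $t\mapsto f(x+te)$ has degree $d$ and has only real roots.
 \item\label{p:derivative} If $f$ is $C$-stable, $d\geq 1$ and $e\in C$, then $\partial_ef$ is $C$-stable.
\end{enumerate}
\end{lem}
\begin{proof}
For Property~\ref{p:parts}, each of the two parts is a limit of $\lambda^{-k}f(\lambda z)$, where $k$ is its degree and $\lambda>0$ tends to $\infty$ or to $0$. Hence it is $C$-stable by Hurwitz's theorem. A homogeneous polynomial that is non-zero at $\ii e$ is also non-zero at $e$.

For Property~\ref{p:lines}, suppose that $f$ is $C$-stable. The coefficient of $t^d$ is non-zero by Property~\ref{p:parts}. There is no root with $\im t>0$, and non-real roots come in conjugate pairs. For the converse, take $t=\ii$.

For Property~\ref{p:derivative}, let $\im z\in C$. The polynomial $t\mapsto f(z+te)$ has degree $d$ and has no root with $\im t\geq 0$. By the Gauss--Lucas theorem, its derivative is non-zero at $t=0$.
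\end{proof}

\begin{dfn}\label{def:dominated}
A \emph{wave term} is an operator $\partial_a^2-\sum_{\ell=1}^p\partial_{b_\ell}^2$, specified by real vectors $a,b_1,\ldots,b_p$. Its \emph{ellipsoid} is the compact convex set
\[
 \Big\{a+\sum_{\ell=1}^p t_\ell b_\ell:\ t\in\zR^p,\ |t|\leq 1\Big\}.
\]
An operator $D$ is \emph{$C$-dominated} if it is a finite sum of wave terms whose ellipsoids lie in the closure of $C$. It is \emph{strictly $C$-dominated} if the sum is non-empty and the ellipsoids lie in $C$.
\end{dfn}

\subsection{Existing results}

Let $F$ be a real homogeneous polynomial and let $e$ be a real vector with $F(e)\neq 0$. Then $F$ is \emph{hyperbolic} in direction $e$ if $t\mapsto F(x+te)$ has only real roots for every real $x$. It is \emph{strictly hyperbolic} if, in addition, these roots are simple whenever $x\notin\zR e$.

\begin{thm}[G{\aa}rding \cite{Garding}]\label{thm:garding}
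Suppose that $F$ is hyperbolic in direction $e$. Let $\Lambda$ be the connected component of the real set $\{F\neq 0\}$ that contains $e$. Then $\Lambda$ is an open convex cone, and $F$ is hyperbolic in every direction in $\Lambda$.
\end{thm}

\begin{thm}[Nuij \cite{Nuij}]\label{thm:nuij}
Every polynomial that is hyperbolic in direction $e$ is a limit of homogeneous polynomials of the same degree that are strictly hyperbolic in direction $e$.
\end{thm}

\begin{obs}\label{obs:topology}
Consider the real homogeneous polynomials of a given degree that do not vanish at $e$. Among these, the hyperbolic ones form a closed set and the strictly hyperbolic ones form an open set.
\end{obs}

The first statement follows from the continuity of roots. For the second, it suffices to check $x$ on the unit sphere of a hyperplane complementary to $e$. This sphere is compact, and simple real roots remain simple and real under small real perturbations.

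The last result is needed only in Section~\ref{sec:alg}. A \emph{polymer} of a graph $G=(V,E)$ is a non-empty connected set $\gamma$ of edges. Its vertex set is denoted $V(\gamma)$.

\begin{thm}[Koteck\'y and Preiss \cite{KP}]\label{thm:KP}
Suppose that complex weights $W(\gamma)$ satisfy
\[
 \sum_{\gamma:\,j\in V(\gamma)}|W(\gamma)|\,e^{|V(\gamma)|}\leq 1\qquad\text{for every }j\in V.
\]
Then $\sum_{B\subseteq E}\prod_\gamma W(\gamma)\neq 0$, where the product is over the polymers that are components of $B$.
\end{thm}

\section{A heat flow that preserves stability}\label{sec:flow}

The goal of this section is to prove Theorem~\ref{thm:flow}. We first determine the sign of $Df$ at a double root of $f$. We then use this sign to show that roots never collide, and finish with an approximation argument.

\subsection{Double roots}

\begin{lem}\label{lem:double}
Let $D$ be strictly $C$-dominated, let $g$ be $C$-stable and let $e\in C$. Suppose that $t=0$ is a root of $t\mapsto g(te)$ of multiplicity exactly~$2$. Then $(Dg)(0)$ and $(\partial_e^2g)(0)$ are non-zero and have the same sign.
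\end{lem}
\begin{proof}
Let $q$ be the homogeneous part of $g$ of lowest degree. By Lemma~\ref{lem:basic}\,\eqref{p:parts}, it is $C$-stable and has no zero in $C$. In particular $q(e)\neq 0$, so the degree of $q$ equals the multiplicity of the root, which is~$2$. Replacing $g$ by $-g$ if necessary, we may assume that $q$ is positive on $C$. Then $(\partial_e^2g)(0)=2q(e)>0$.

Write $q(x,y)$ for the symmetric bilinear form with $q(x,x)=q(x)$. For $a\in C$ and real $x$, the quadratic $t\mapsto q(x+ta)$ has real roots. Hence
\begin{equation}\label{eq:reverseCS}
 q(a,x)^2\geq q(a)\,q(x).
\end{equation}
It follows that $q(a,x)\neq 0$ for $x\in C$. Since $C$ is connected and $q(a,a)>0$, we have $q(a,x)>0$ for all $x\in C$.

Now consider a wave term of $D$, with vectors $a,b_1,\ldots,b_p$. Its ellipsoid lies in $C$, so $a\in C$ and
\[
 q(a)+\sum_\ell t_\ell\,q(a,b_\ell)>0\qquad\text{whenever }|t|\leq 1.
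\]
Minimising over $t$ gives $\sum_\ell q(a,b_\ell)^2<q(a)^2$. Together with \eqref{eq:reverseCS}, this yields
\[
 \sum_\ell q(b_\ell)\leq\frac{1}{q(a)}\sum_\ell q(a,b_\ell)^2<q(a).
\]
The contribution of this term to $(Dg)(0)$ is $2q(a)-2\sum_\ell q(b_\ell)$, which is therefore positive. Summing over the terms gives $(Dg)(0)>0$.
\end{proof}

\subsection{Strictly hyperbolic polynomials}

To prevent roots from arriving from infinity, we homogenise with an extra variable $w$. The operator $D$ acts only on the original variables.

\begin{lem}\label{lem:strict}
Let $D$ be a non-empty sum of wave terms on $\zR^m$, and let $K\subseteq\zR^m$ be a convex set that contains their ellipsoids and a vector $e$. Let $F(x,w)$ be a homogeneous polynomial on $\zR^m\times\zR$ that is strictly hyperbolic in direction $(e,0)$ and has no zero in $K\times\{0\}$. Then
\[
 F_\tau:=e^{-\tau w^2D}F
\]
is strictly hyperbolic in direction $(e,0)$ for every $\tau\geq 0$.
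\end{lem}
\begin{proof}
Each $F_\tau$ is homogeneous of the same degree as $F$, and
\begin{equation}\label{eq:infinity}
 F_\tau(x,0)=F(x,0)\qquad\text{for all }x.
\end{equation}
Assume for a contradiction that some $F_\tau$ is not strictly hyperbolic, and let $\tau_0$ be the infimum of all such $\tau\geq 0$. By Observation~\ref{obs:topology}, $\tau_0>0$, and $F_{\tau_0}$ is hyperbolic but not strictly hyperbolic.

Thus there is a real point $(x_0,w_0)\notin\zR(e,0)$ such that $t\mapsto F_{\tau_0}(x_0+te,w_0)$ has a root of multiplicity $\mu\geq 2$. By \eqref{eq:infinity} and the strict hyperbolicity of $F$, we have $w_0\neq 0$. After scaling the point and moving it along $(e,0)$, we may assume that $w_0=1$ and that the root is $t=0$. Let $f_\tau(x):=F_\tau(x,1)$, so that $f_\tau=e^{-\tau D}f_0$.

Let $\Lambda$ be the cone that Theorem~\ref{thm:garding} associates with $F_{\tau_0}$ and $(e,0)$, and let $C:=\{x:(x,0)\in\Lambda\}$. This is an open convex cone. The set $K\times\{0\}$ is connected and contains $(e,0)$. By \eqref{eq:infinity}, it contains no zero of $F_{\tau_0}$. Hence $K\subseteq C$, so $D$ is strictly $C$-dominated. Furthermore, $f_{\tau_0}$ is $C$-stable by Theorem~\ref{thm:garding} and Lemma~\ref{lem:basic}\,\eqref{p:lines}.

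Define
\[
 g(y):=(\partial_e^{\mu-2}f_{\tau_0})(x_0+y).
\]
By Lemma~\ref{lem:basic}\,\eqref{p:derivative}, $g$ is $C$-stable, and $t\mapsto g(te)$ has a root of multiplicity exactly $2$ at $t=0$. So Lemma~\ref{lem:double} applies to $g$.

We now go slightly backwards in time. For $0<\delta<\tau_0$, let
\[
 p_\delta(t):=\frac{d^{\mu-2}}{dt^{\mu-2}}f_{\tau_0-\delta}(x_0+te)=(e^{\delta D}g)(te).
\]
Since $F_{\tau_0-\delta}$ is hyperbolic, Rolle's theorem shows that $p_\delta$ has only real roots. On the other hand, as $\delta\to0$,
\[
 \frac1\delta\,p_\delta(\sqrt\delta\,\xi)\longrightarrow\frac12(\partial_e^2g)(0)\,\xi^2+(Dg)(0),
\]
locally uniformly in $\xi\in\zC$. By Lemma~\ref{lem:double}, the two coefficients on the right are non-zero and have the same sign. The limit therefore has two non-real roots, contradicting Hurwitz's theorem.
\end{proof}

\subsection{Putting the pieces together}

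\begin{restated}{thm:flow}
\stateflow
\end{restated}
\begin{proof}
We may assume that $D\neq0$ and that $f$ has degree $d\geq 2$. Fix $e\in C$ and let $F(x,w):=w^df(x/w)$. By Lemma~\ref{lem:basic}, applied to $f$ and to its part of highest degree, $F$ is hyperbolic in direction $(e,0)$ and has no zero in $C\times\{0\}$.

For $\eps>0$, let $D_\eps$ be obtained from $D$ by replacing the vector $a$ of every wave term by $a+\eps e$. The ellipsoids of $D_\eps$ lie in $C$. Let $K$ be the convex hull of these ellipsoids and $e$. This is a compact subset of $C$.

By Theorem~\ref{thm:nuij}, $F$ is the limit of strictly hyperbolic polynomials $F^{(k)}$. Since $K$ is compact, $F^{(k)}$ has no zero in $K\times\{0\}$ once $k$ is large. For such $k$, Lemma~\ref{lem:strict} shows that $e^{-w^2D_\eps}F^{(k)}$ is hyperbolic in direction $(e,0)$.

Let $k\to\infty$ and then $\eps\to0$. Each limit takes the non-zero value $F(e,0)$ at $(e,0)$. So, by Observation~\ref{obs:topology}, $e^{-w^2D}F$ is hyperbolic in direction $(e,0)$. Setting $w=1$, we find that $t\mapsto(e^{-D}f)(x+te)$ has degree $d$ and has only real roots, for every real $x$. As $e\in C$ was arbitrary, $e^{-D}f$ is $C$-stable by Lemma~\ref{lem:basic}\,\eqref{p:lines}.
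\end{proof}

\section{The Lee--Yang theorem}\label{sec:LY}

Throughout this section, we fix an instance of \eqref{eq:general} in which all measures are admissible.

\subsection{From spins to pairing gadgets}

We begin by completing the square on every edge. Since $M_{jk}$ has norm at most~$1$, the matrix
\[
 \begin{pmatrix}I&M_{jk}\\ M_{jk}^T&I\end{pmatrix}
\]
is positive semidefinite. Let $A_{jk}$ be its symmetric square root. Let $\kappa_j$ be the sum of the couplings of the edges at $j$, and define
\begin{equation}\label{eq:Q}
 Q(s):=\cH(s)+\frac12\sum_{j\in V}\kappa_j|s_j|^2
 =\sum_{jk\in E}\frac{J_{jk}}2\left((s_j^0+s_k^0)^2+\left|A_{jk}\begin{pmatrix}s_j^\perp\\ s_k^\perp\end{pmatrix}\right|^2\right).
\end{equation}
This is a positive semidefinite quadratic form on $(\zR^N)^V$. We write $Q(\partial)$ for the operator obtained by substituting, for each coordinate of $s$, the derivative in the corresponding coordinate of $\mathbf h$.

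The added terms are absorbed into the vertex measures. By admissibility, their Fourier transforms are
\[
 F_j(h):=\int e^{-\kappa_j|s|^2/2+h\cdot s}\,\nu_j(ds)=c_j\prod_r\Big(1+\frac{h\cdot h}{\rho_{j,r}}\Big).
\]
For a positive integer $R$, define the polynomials
\[
 P_R(\mathbf h):=\prod_{j\in V}c_j\prod_{r\leq R}\Big(1+\frac{h_j\cdot h_j}{\rho_{j,r}}\Big)\qquad\text{and}\qquad Z_R:=e^{Q(\partial)}P_R .
\]

When every $M_{jk}$ is the identity, $Z_R(\mathbf 0)$ is the partition function of a holant problem with nonnegative constraints. Each monomial of $Q(\partial)$ supplies an edge or a loop, both ends of which carry one of $N$ colours. Each factor of $P_R$ is a gadget that is either unused or pairs two half-edges of the same colour. The next lemma shows that these problems converge to the spin system.

\begin{lem}\label{lem:limit}
The function $Z$ is entire, and $Z_R\to Z$ locally uniformly on $(\zC^N)^V$ as $R\to\infty$.
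\end{lem}
\begin{proof}
The integral defining $Z$ converges absolutely and locally uniformly, because each $\nu_j$ integrates $e^{b|s|^2}$ for every $b$. So $Z$ is entire.

Since $Q$ is positive semidefinite, there is a centred Gaussian vector $\phi\in(\zR^N)^V$ with $\zE\,e^{\phi\cdot s}=e^{Q(s)}$ for all $s$. By Fubini's theorem,
\[
 Z(\mathbf h)=\int e^{Q(s)+\mathbf h\cdot s}\prod_je^{-\kappa_j|s_j|^2/2}\nu_j(ds_j)=\zE\prod_jF_j(h_j+\phi_j).
\]
Comparing coefficients of $s$ in the identity $\zE\,e^{(\mathbf h+\phi)\cdot s}=e^{Q(s)}e^{\mathbf h\cdot s}$ shows that $\zE\,p(\mathbf h+\phi)=(e^{Q(\partial)}p)(\mathbf h)$ for every polynomial $p$. In particular,
\[
 Z_R(\mathbf h)=\zE\,P_R(\mathbf h+\phi).
\]

The polynomials $P_R(\mathbf h)$ converge locally uniformly to $\prod_jF_j(h_j)$. Since each sum $\sum_r1/\rho_{j,r}$ is finite, for every $\eta>0$ there is a constant $c_\eta$, independent of $R$, such that
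\[
 |P_R(\mathbf h)|\leq\prod_jc_j\prod_r\Big(1+\frac{|h_j|^2}{\rho_{j,r}}\Big)\leq c_\eta\,e^{\eta|\mathbf h|^2}.
\]
Choose $\eta$ so small that $\zE\,e^{2\eta|\phi|^2}$ is finite. The result now follows by dominated convergence, applied to the supremum of the error over a compact set of fields.
\end{proof}

\subsection{Stability of the gadgets}

For $y,y'\in\zC^N$, let $\langle y,y'\rangle:=y^0y'^0-y^\perp\cdot y'^\perp$. The \emph{light cone} is
\[
 L:=\{y\in\zR^N:y^0>|y^\perp|\}.
\]

\begin{lem}\label{lem:gadget}
For every $\rho>0$, the polynomial $1-\langle y,y\rangle/\rho$ is $L$-stable.
\end{lem}
\begin{proof}
Suppose that $\langle y,y\rangle=\rho$, where $y=x+\ii v$ with $x$ real and $v\in L$. Taking imaginary parts gives $x^0v^0=x^\perp\cdot v^\perp$, which implies $|x^0|\leq|x^\perp|$. Taking real parts then gives $\rho=\langle x,x\rangle-\langle v,v\rangle<0$, a contradiction.
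\end{proof}

\begin{lem}\label{lem:finite}
For every $R$, we have $Z_R(\mathbf h)\neq0$ whenever $\re h_j^0>|\im h_j^\perp|$ for all $j\in V$.
\end{lem}
\begin{proof}
Change variables by $h_j^0=-\ii y_j^0$ and $h_j^\perp=y_j^\perp$. The condition on $\mathbf h$ becomes $\im\mathbf y\in L^V$. Also, $h_j\cdot h_j=-\langle y_j,y_j\rangle$. So, by Lemma~\ref{lem:gadget}, $P_R$ becomes a real polynomial in $\mathbf y$ that is $L^V$-stable.

We have $\partial/\partial h_j^0=\ii\,\partial/\partial y_j^0$. By \eqref{eq:Q}, the operator $Q(\partial)$ therefore becomes $-D$, where
\[
 D=\sum_{jk\in E}\Big(\partial_{a_{jk}}^2-\sum_{\ell=1}^{2N-2}\partial_{b_{jk,\ell}}^2\Big).
\]
Here $a_{jk}$ has entry $\sqrt{J_{jk}/2}$ in the coordinates $y_j^0$ and $y_k^0$. The vector $b_{jk,\ell}$ is $\sqrt{J_{jk}/2}$ times the $\ell$-th column of $A_{jk}$, placed in the coordinates $(y_j^\perp,y_k^\perp)$. All other entries are zero.

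We check that $D$ is $L^V$-dominated. The diagonal blocks of $A_{jk}A_{jk}^T$ are identity matrices, so the first $N-1$ rows of $A_{jk}$ are orthonormal, as are the last $N-1$ rows. Hence, if $|t|\leq1$, then both halves of $A_{jk}t$ have norm at most $1$. It follows that every point $\mathbf y$ of the ellipsoid for $jk$ satisfies $y_j^0\geq|y_j^\perp|$ and $y_k^0\geq|y_k^\perp|$, and is zero at all other vertices. So the ellipsoid lies in the closure of $L^V$.

By Theorem~\ref{thm:flow}, the polynomial $Z_R=e^{-D}P_R$ is $L^V$-stable as a function of $\mathbf y$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:LY}}

\begin{restated}{thm:LY}
\stateLY
\end{restated}
\begin{proof}
The region in the statement is open and convex. By Lemmas~\ref{lem:limit} and~\ref{lem:finite} and Hurwitz's theorem, $Z$ is either zero-free or identically zero on this region. The second case is impossible, since $Z$ is entire and $Z(\mathbf 0)>0$.

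For the last assertion, take $\nu_j=\sigma$, which is admissible by Lemma~\ref{lem:examples}. Take also $J_{jk}=\beta$, $M_{jk}=I$ and $h_j=(h,0)$. This gives $Z_G(\beta,h)\neq0$ for $\re h>0$. Reversing all spins shows that $Z_G(\beta,-h)=Z_G(\beta,h)$, which deals with $\re h<0$.
\end{proof}

\begin{rem}
Lemma~\ref{lem:finite} would be false if $Q$ were replaced by $\cH$. For two vertices with one gadget each, and $a,J>0$, we have
\[
 e^{J\partial_1\cdot\partial_2}\,(a+h_1\cdot h_1)(a+h_2\cdot h_2)=(a+h_1\cdot h_1)(a+h_2\cdot h_2)+4J\,h_1\cdot h_2+2NJ^2 .
\]
Put $h_1=(\ii x,0)$ and $h_2=(\ii\sqrt{a+v},0)$ with $v>0$. The result is a quadratic in $x$ with discriminant $4\big(av^2-2(N-2)J^2v+4aJ^2\big)$. If $(N-2)J>2a$, then this is negative for a suitable $v$. There is then a zero with $\re h_1^0>0$, and it persists when $h_2^0$ is given a small positive real part.
\end{rem}

\section{Approximating the partition function}\label{sec:alg}

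In this section, we prove Theorem~\ref{thm:alg} using the interpolation method of Barvinok \cite{Barvinok} and of Patel and Regts \cite{PR}. We expand in the coupling at a large field, and then use Theorem~\ref{thm:LY} to move to the required field. Lebowitz and Penrose \cite{LP} combined a convergent expansion with the Lee--Yang theorem in a similar way to prove analyticity.

Throughout, $N$, $\Delta$ and $\beta>0$ are fixed, and $G$ has $n$ vertices and maximum degree at most $\Delta$. We allow complex arguments in $Z_G(b,u)$, and we write $F(u):=\int e^{us^0}\sigma(ds)$. When $\re u>0$, we have $F(u)\neq0$ by \eqref{eq:bessel}. So $\sigma_u(ds):=e^{us^0}\sigma(ds)/F(u)$ is a complex measure of total mass~$1$.

\subsection{Large fields}

\begin{lem}\label{lem:large}
There is an integer $u_0\geq2$, depending only on $N$, $\Delta$ and $\beta$, such that $Z_G(b,u)\neq0$ whenever $|b|\leq2\beta$ and $|u-u_0|\leq1$.
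\end{lem}
\begin{proof}
Let $\omega:=1-s^0$. For real $x>0$, let $\lambda(x):=\int\omega\,d\sigma_x$. This tends to $0$ as $x\to\infty$. Write $u=x+\ii y$, where $|y|\leq1$. We will choose $u_0$ large, so we may assume that $\lambda(x)\leq1/2$. Then
\[
 |F(u)|=F(x)\left|\int e^{-\ii y\omega}d\sigma_x\right|\geq F(x)(1-\lambda(x))\geq F(x)/2 .
\]
Thus $|\sigma_u|\leq2\sigma_x$.

Let $f_{jk}:=e^{b(s_j\cdot s_k-1)}-1$. Expanding the product of the factors $1+f_{jk}$ gives
\[
 Z_G(b,u)=e^{b|E|}F(u)^n\sum_{B\subseteq E}\prod_\gamma W(\gamma),\qquad
 W(\gamma):=\int\prod_{jk\in\gamma}f_{jk}\prod_{j\in V(\gamma)}\sigma_u(ds_j),
\]
where $\gamma$ ranges over the components of $B$.

For unit vectors, $1-s_j\cdot s_k=\frac12|s_j-s_k|^2\leq2(\omega_j+\omega_k)$. So, with $A:=\max(1,4\beta e^{4\beta})$, we have $|f_{jk}|\leq A(\omega_j+\omega_k)\leq4A$. A polymer with $p$ edges has at most $2p$ vertices and contains a matching with at least $p/(2\Delta)$ edges. Use the first bound on the edges of this matching and the second bound on the others. If $2A\lambda(x)\leq1$, this gives
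\[
 |W(\gamma)|\leq\Big(16A\,(2A\lambda(x))^{1/(2\Delta)}\Big)^p .
\]
For sufficiently large $u_0$, the right-hand side is at most $(2e^2\Delta^2)^{-p}$.

At most $\Delta^{2p}$ polymers with $p$ edges contain a given vertex, since each is traced out by a walk of length $2p$ from that vertex. The sum in Theorem~\ref{thm:KP} is therefore at most $\sum_{p\geq1}2^{-p}=1$, and the result follows.
\end{proof}

\subsection{Taylor coefficients}

The map $u(z):=u_0(1-z)/(1+z)$ takes the open unit disc onto the right half-plane. Fix $r\in(0,1)$ such that $|u(z)-u_0|\leq1$ for $|z|\leq r$. By Lemma~\ref{lem:large}, we can write
\begin{equation}\label{eq:taylor}
 \log Z_G(b,u(z))=\sum_{k,\ell\geq0}c_{k\ell}\,b^kz^\ell
\end{equation}
on a neighbourhood of the closed polydisc $|b|\leq2\beta$, $|z|\leq r$. We choose the branch for which $c_{00}$ is real.

\begin{lem}\label{lem:coefficients}
The coefficients $c_{k\ell}$ with $k,\ell\leq m$ can be computed with additive error $2^{-p}$ in time $e^{O(m)}\cdot\mathrm{poly}(n,p)$.
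\end{lem}
\begin{proof}
All identities in this proof are between formal power series in $b$ and $z$. For $B\subseteq E$, define
\[
 Y_B:=\int\prod_{jk\in B}e^{b\,s_j\cdot s_k}\prod_{j\in V}\sigma_{u(z)}(ds_j),\qquad
 \Psi_B:=\sum_{B'\subseteq B}(-1)^{|B\setminus B'|}\log Y_{B'} .
\]
By M\"obius inversion, $\log Z_G(b,u(z))=n\log F(u(z))+\sum_{B\subseteq E}\Psi_B$.

The series $Y_B$ is multiplicative over vertex-disjoint unions, so $\Psi_B=0$ unless $B$ is a polymer. Furthermore, $\Psi_B$ is divisible by $b^{|B|}$. To see this, give every edge its own coupling, and note that $\Psi_B$ vanishes when any one of the couplings on $B$ is zero. So only polymers with at most $m$ edges are needed. There are $ne^{O(m)}$ of them, and they can be listed by enumerating walks. Each has at most $2^m$ subsets $B'$.

To compute $Y_{B'}$ up to order $m$ in $b$, expand the exponentials and the inner products. There are at most $4^m$ choices of edge multiplicities, and at most $N^m$ choices of coordinates. Each resulting term is a product of $O(m)$ single-spin integrals, each of a monomial of degree at most $m$ against $\sigma_{u(z)}$.

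The moments of $\sigma$ are explicit rational numbers. So the first $m+1$ Taylor coefficients of each single-spin integral can be computed to any polynomial number of bits in polynomial time, by expanding $e^{u_0s^0}$ as a power series. Products and logarithms of the truncated series lose only $\mathrm{poly}(m)$ bits of precision, and the final sum loses $O(m+\log n)$ bits.
\end{proof}

\subsection{Proof of Theorem \ref{thm:alg}}

\begin{restated}{thm:alg}
\statealg
\end{restated}
\begin{proof}
If $\beta=0$, then $Z_G(0,h)=F(h)^n$ and both parts are immediate. So let $\beta>0$. For the first part, we may assume by symmetry that $h>0$. Then $h=u(z_*)$, where $z_*:=(u_0-h)/(u_0+h)\in(-1,1)$. Fix $\rho$ with $|z_*|<\rho<1$.

By Theorem~\ref{thm:LY}, the function $z\mapsto\log Z_G(\beta,u(z))$ continues analytically to the whole unit disc. Write its Taylor series as $\sum_\ell a_\ell z^\ell$. By \eqref{eq:taylor}, we have $a_\ell=\sum_kc_{k\ell}\beta^k$. The continuation is real for real $z$, so its value at $z_*$ is the real logarithm of $Z_G(\beta,h)$.

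We next bound the coefficients. If a power series is holomorphic near a closed polydisc, then its non-constant coefficients can be read off from the Fourier coefficients of its real part on the boundary torus. This gives the Borel--Carath\'eodory bound: if the real part is at most $T$ and the constant term is nonnegative, then each non-constant term has absolute value at most $2T$ on the polydisc. In our case,
\[
 \log|Z_G(b,u)|\leq|b|\,|E|+|u|\,n ,
\]
and Jensen's inequality gives $c_{00}\geq0$ and $a_0\geq0$. Hence there is a constant $K$, depending only on the fixed parameters, such that
\[
 |c_{k\ell}|\leq Kn\,(2\beta)^{-k}r^{-\ell}\qquad\text{and}\qquad|a_\ell|\leq Kn\,\rho^{-\ell}.
\]

By the second bound, there is an $m_1=O(\log(2n/\eps))$ with $\sum_{\ell>m_1}|a_\ell z_*^\ell|\leq\eps/4$. By the first bound,
\[
 \sum_{\ell\leq m_1}\ \sum_{k>m_2}|c_{k\ell}\,\beta^kz_*^\ell|\leq Kn\,(m_1+1)\,r^{-m_1}2^{-m_2},
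\]
which is at most $\eps/4$ for a suitable $m_2=O(\log(2n/\eps))$. Thus
\[
 \Big|\log Z_G(\beta,h)-\sum_{\ell\leq m_1}\sum_{k\leq m_2}c_{k\ell}\,\beta^kz_*^\ell\Big|\leq\eps/2 .
\]
By Lemma~\ref{lem:coefficients}, the double sum can be computed to within $\eps/4$ in time polynomial in $n$ and $1/\eps$. Exponentiating it to within a factor $e^{\pm\eps/4}$ gives the FPTAS.

For the second part, note that $|s_j^0|\leq1$ implies $|\log Z_G(\beta,h)-\log Z_G(\beta,0)|\leq|h|\,n$ for real $h$. Fix a positive rational $h\leq\min(\eta,1)/2$ and apply the first part with this field and with $\eps=h$.
\end{proof}

\end{document}
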